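\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\newcommand{\pr}{\mathbf{Pr}}
\newcommand{\ex}{\mathbf{E}}
\newcommand{\Po}{\mathrm{Po}}

\title{Connectivity and the first frozen solutions of random $k$-SAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, asymptotically in $k$, the density at which the solution space of random $k$-SAT stops being connected, and we do the same for random $k$-NAE-SAT. Write the number of clauses per variable as $a2^k/k$, and let $a^*=1.678\ldots$ be the positive root of $(1+a)e^{-a}=1/2$. If $a<a^*$, then with high probability \emph{every} solution can be turned into every other one by changing at most $\ln n$ variables at a time, passing only through solutions. If $a>a^*$, then with high probability some solution has nearly all of its variables frozen, even against steps that change a small linear number of variables. For $a<\ln 2$ it is enough to change one variable at a time, so Glauber dynamics is irreducible.

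Thus the connected phase ends when the first frozen solution appears. For $k$-SAT, connectivity was previously known only up to density about $2\ln k/k$, which is exponentially smaller than the threshold.
\end{abstract}

\section{Introduction}

Statistical physics gives a detailed account of how the solutions of a random constraint satisfaction problem (CSP) are arranged, and of how the arrangement changes with the density of constraints \cite{kmrsz}. The account opens with a phase in which the solution space is in one piece. One can walk from any solution to any other, altering $o(n)$ variables per step and never violating a constraint. Later some solutions are cut off, although the bulk stays together. At the \emph{clustering threshold} the bulk breaks up too. At the \emph{freezing threshold} most solutions acquire \emph{frozen variables}, which no such walk can alter.

The later transitions concern a typical solution, and much is now proved about them. Molloy and Restrepo \cite{mr} found the exact freezing threshold for a family of CSPs that includes $k$-NAE-SAT. For $k$-SAT, Wang, Yin, Yu and Zhang \cite{wyyz} recently showed that almost all solutions are connected up to density $(1+o_k(1))2^k\ln k/k$, and located the freezing threshold just above that.

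The first transition is of a different kind, because it concerns \emph{every} solution. One exceptional solution among exponentially many is enough to end the first phase, so studying a random solution cannot establish that phase. For random $k$-SAT, the whole solution space was known to be connected only as far as the pure literal rule succeeds, which is density $(2+o_k(1))\ln k/k$ \cite{ach,mcore}. It was known to be disconnected from density $(1+o_k(1))2^k\ln k/k$ \cite{ac}. These bounds differ by a factor of about $2^{k-1}$.

In this paper we close the gap, up to a factor $1+o_k(1)$. We use the notions of path and frozen variable from \cite{mr}.

\begin{definition}
An \emph{$\ell$-path} is a sequence of solutions in which consecutive terms are at Hamming distance at most $\ell$. The \emph{$\ell$-component} of a solution $\s$ consists of the solutions joined to $\s$ by an $\ell$-path.
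\end{definition}

\begin{definition}
A variable is \emph{$\ell$-frozen} with respect to $\s$ if it takes only one value on the $\ell$-component of $\s$.
\end{definition}

Let $F$ be a random instance of $k$-SAT or $k$-NAE-SAT with $n$ variables and $\lfloor rn\rfloor$ constraints. We measure the density by the parameter $a$, where
\[
r=a\,\frac{2^k}{k}\quad\text{for $k$-SAT},\qquad r=a\,\frac{2^{k-1}}{k}\quad\text{for $k$-NAE-SAT}.
\]
Both $k$ and $a>0$ are fixed, and \emph{w.h.p.}\ means with probability $1-o(1)$ as $n\to\infty$. On this scale the clustering and freezing thresholds are at $a=(1+o_k(1))\ln k$. Define $a^*=1.678\ldots$ by
\[
(1+a^*)e^{-a^*}=\tfrac12 .
\]
All of our theorems hold for both models.

\begin{theorem}\label{mt}
For every $\eta>0$ and all sufficiently large $k$:
\begin{enumerate}
\item[(a)] If $a\le a^*-\eta$, then w.h.p.\ every two solutions of $F$ are joined by a $(\ln n)$-path, and no variable is $(\ln n)$-frozen with respect to any solution.
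\item[(b)] If $a^*+\eta\le a\le\sqrt k$, then w.h.p.\ $F$ has a solution with respect to which at least $(1-k^{-5})n$ variables are $(k^{-5}n)$-frozen, and $F$ has more than one $(k^{-5}n)$-component.
\end{enumerate}
\end{theorem}

So $a^*$ is the threshold both for disconnection and for the existence of a frozen solution, for every step size from $\ln n$ to $k^{-5}n$. The upper limit $\sqrt k$ in part (b) is far past the point where typical solutions freeze.

At a constant fraction of this density, single flips suffice.

\begin{theorem}\label{mt2}
For every $\eta>0$ and all sufficiently large $k$: if $a\le\ln2-\eta$, then w.h.p.\ every two solutions of $F$ are joined by a $1$-path.
\end{theorem}

The main part of the proof does not depend on the size of $a$. It shows that a solution is either confined to a tiny region or connected to almost everything.

\begin{theorem}\label{mt3}
For every $A>0$ there is an $L$ such that, for all sufficiently large $k$ and all $a\le A$, w.h.p.\ exactly one $1$-component of $F$ has Hamming diameter at least $Ln/k$. It contains all but an $e^{-\Omega(n)}$ fraction of the solutions.
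\end{theorem}

Here is where the constants come from. Given an assignment, the \emph{load} of a variable is the number of clauses in which it supplies the only true literal. The loads behave like independent Poisson variables with mean $a$. There are $2^n$ assignments, and being a solution costs a factor of only about $e^{-an/k}$. So we expect a solution with all loads at least 1 when $1-e^{-a}>\frac12$, that is, when $a>\ln2$. Such a solution admits no single flip. However, variables of load 1 form short cycles, and a whole cycle can be flipped in one step. To prevent this, nearly all loads must be at least 2, which becomes possible when $1-(1+a)e^{-a}>\frac12$.

Our thresholds are asymptotic in $k$, and we do not prove that Theorem~\ref{mt2} is sharp. For single flips we only place the onset of disconnection between $\ln2-o_k(1)$ and $a^*+o_k(1)$.

\subsection{Moving between solutions}

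Glauber dynamics, which resamples one variable at a time, is the standard Markov chain for sampling from a spin system. For $k$-SAT it has the drawback that it need not be irreducible. Theorem~\ref{mt2} shows that on a random formula it is irreducible up to density $(\ln2-o_k(1))2^k/k$. Theorem~\ref{mt}(b) shows that this is the right order of magnitude, and that past $a^*$ no chain that makes $o(n)$ changes per step and stays among the solutions is irreducible.

Our proofs are constructive. The paths in Theorems~\ref{mt}(a) and~\ref{mt2} have length $O(n^2)$, and w.h.p.\ a polynomial time algorithm finds one for every pair of endpoints (see the end of Section~\ref{sbelow}). On worst-case formulas, deciding whether two given solutions are joined by a $1$-path is PSPACE-complete \cite{gkmp}.

\subsection{Related work}

Gaps in the solution space of random $k$-SAT were first proved to exist in \cite{mmz,art}, and \cite{art} also established frozen variables. Achlioptas and Coja-Oghlan \cite{ac} showed that the space shatters, and that typical solutions have rigid variables, from $a=(1+o_k(1))\ln k$. The exact freezing threshold for typical solutions was found for graph colouring in \cite{mcol} and for symmetric boolean CSPs in \cite{mr}. For $k$-XOR-SAT, linear algebra makes all solutions alike, and the clusters are known in detail \cite{am,ikkm}.

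Chen, Mani and Moitra \cite{cmm} proved that almost all solutions of random $k$-SAT lie in one $O(\log n)$-component for $r\le2^{k/6}$, and \cite{cgg} raised this to $2^{0.227k}$. The closest work to ours is \cite{wyyz}. It obtains a giant $1$-component up to $a=\ln k+\ln\ln k+\gamma_*-o_k(1)$, where $\gamma_*\approx0.871$. These results reach far for almost all solutions, but they leave an exceptional set about which nothing is said. That set is our subject.

The end of the connected phase has sometimes been associated with the Gibbs uniqueness threshold (see the introduction of \cite{bh}), which is of order $\ln k/k$ \cite{ms}. Theorem~\ref{mt} shows that it comes exponentially later. Braunstein, Dall'Asta, Semerjian and Zdeborov\'a \cite{bdsz} studied atypically frozen solutions of hypergraph 2-colouring by non-rigorous methods, including solutions that admit no single flip.

We borrow several ideas. Flipping a variable by recursively repairing the clauses that it would break is used in \cite{sem,fix,wyyz}, and \cite{wyyz} applies common repairs to two nearby solutions. The principle that several nearby but decorrelated assignments cannot all be atypical underlies the multi-overlap-gap arguments of \cite{rv,gs,bh}. We use it to construct paths rather than to rule them out. The role of variables of load 1, and the union argument in Section~\ref{sabove}, come from the study of flippable sets in \cite{mr}. Strengthening a weak second moment bound by concentration goes back to Frieze \cite{frieze}.

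\section{CSP models}\label{smodel}

Let $V$ be the set of $n$ variables. A \emph{clause} is an ordered $k$-tuple of literals on distinct variables. A \emph{constraint} of $k$-SAT is one clause. A constraint of $k$-NAE-SAT consists of a clause and its \emph{opposite}, obtained by negating every literal. The random instance $F$ has $M=\lfloor rn\rfloor$ independent, uniformly random constraints. In both models it therefore has $(1+o(1))a2^kn/k$ clauses.

We write $d(x,y)$ for Hamming distance, $-x$ for the complement of an assignment $x$, and $x\oplus S$ for the result of flipping the variables in $S$. We let $T_x(c)$ be the set of variables whose literals in the clause $c$ are true under $x$.

\begin{definition}
Let $x$ be any assignment. A constraint is \emph{critical} for $x$, with \emph{essential variable} $u$, if it has a clause $c$ with $T_x(c)=\{u\}$. The \emph{load} of $u$ is the number of constraints in which $u$ is essential. A variable of load $0$ is \emph{free}.
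\end{definition}

A constraint has at most one essential variable for $x$. Flipping a free variable of a solution gives another solution.

In the \emph{Poisson model} the number of constraints is $\Po(rn)$. The numbers of constraints in disjoint classes are then independent Poisson variables. In particular, the loads under a fixed $x$ are independent and distributed as $\Po(a)$. The probability of an event for $F$ is at most $O(\sqrt n)$ times its probability in the Poisson model, so we prove exponentially small bounds in the Poisson model without further comment.

From $\pr(\Po(\mu)\ge t)\le(e\mu/t)^t$ we see that for every $\zeta>0$ there is a $\zeta'>0$ such that
\begin{equation}\label{tail}
\pr(\Po(\mu)\ge\zeta n)\le e^{-5n}\qquad\text{whenever }\mu\le\zeta'n .
\end{equation}
This beats a union bound over four assignments or subsets of $V$. A set of at most $n/\sqrt k$ variables can be chosen in only $e^{o_k(1)n}$ ways.

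To bound an expected number of clauses from above, we may treat the $k$ literals as independent, at the cost of a factor $1+o(1)$. For example, if $d(x,y)=sn$ and the literals of $c$ are independent, then
\begin{equation}\label{both}
\pr\big(|T_x(c)|=|T_y(c)|=1\big)=k2^{-k}\left[(1-s)^k+(k-1)s^2(1-s)^{k-2}\right].
\end{equation}
The first term in the bracket covers the case $T_x(c)=T_y(c)$. The second is $O(1/k)$, uniformly in $s$.

We need some expansion properties, which are proved in Appendix~\ref{aexp}. The \emph{incidence graph} joins each constraint to its variables. A connected graph has (edges)$\,-\,$(vertices)$\,+\,1$ \emph{independent cycles}.

\begin{lemma}\label{lexp}
For all $A>0$ and $\theta,\zeta\in(0,1]$ there is a $\delta_0>0$ such that, for large $k$ and $a\le A$, w.h.p.:
\begin{enumerate}
\item[(a)] For every $W\subseteq V$ with $|W|\le\delta_0n$, at most $(1+\zeta)|W|/(\theta k)$ constraints have $\theta k$ or more variables in $W$.
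\item[(b)] Every connected subgraph of the incidence graph with at most $3\ln n/\ln k$ variables and at most $3\ln n/\ln k$ constraints has fewer than $\theta k$ independent cycles.
\item[(c)] Every variable lies in at most $\ln n$ constraints.
\end{enumerate}
\end{lemma}

We also use the following known bound. See \cite{ac,mrt}, or the proof of the transfer theorem in the appendix of \cite{mr}.

\begin{lemma}\label{lcount}
For large $k$ and fixed $r\le2^k/10$, a random instance of $k$-NAE-SAT with $M=\lfloor rn\rfloor$ constraints w.h.p.\ has at least $2^n(1-2^{1-k})^Me^{-o(n)}$ solutions.
\end{lemma}

Call $x$ an \emph{NAE-solution} of an instance if both $x$ and $-x$ are solutions. Adding the opposite clauses turns random $k$-SAT into random $k$-NAE-SAT. So Lemma~\ref{lcount} bounds the number of NAE-solutions in both models.

\section{Safe solutions}\label{ssafe}

Throughout this section $A$ is fixed, $a\le A$, $k$ is large, and
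\[
\delta=\tfrac12e^{-2A}.
\]
We connect two solutions by moving both of them, so we work with \emph{pairs} $P=(x,y)$ of assignments. Let $\Delta(P)$ be the set of variables on which $x$ and $y$ differ. A variable is \emph{free for $P$} if it is free for both $x$ and $y$. The distance between $(x,y)$ and $(x',y')$ is $\max\{d(x,x'),d(y,y')\}$. Pairs $P_1,P_2,\ldots$ are \emph{$t$-separated} if any two assignments taken from different pairs are at distance at least $t$.

Our first lemma says that two nearby solutions can be brought one step closer, provided that many variables are free for both. Nothing is assumed about where the free variables lie. The proof is in Appendix~\ref{arep}.

\begin{lemma}\label{lrep}
There is an $\e\in(0,\delta/4)$ such that, for large $k$, the following holds w.h.p. Let $P=(\s,\tau)$ be any pair of solutions with $0<|\Delta(P)|\le2\e n$ and with at least $\delta n$ free variables. Then there is a set $Z$ of at most $n/k$ variables, meeting $\Delta(P)$ in a single variable $v$, such that $\s$ is joined to $\s\oplus Z$, and $\tau$ is joined to $\tau\oplus(Z\setminus\{v\})$, by $1$-paths of length at most $|Z|$.
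\end{lemma}

Fix this $\e$. The hypothesis on free variables can fail, and an application of Lemma~\ref{lrep} might destroy it. The next lemma will let us restore it. Moving a distance of a large multiple of $n/k$ renews nearly all critical constraints, but there are only $e^{o_k(1)n}$ ways to move that far. So a choice among $2^n$ starting points cannot make many such neighbours atypical at once. The proof is in Appendix~\ref{asep}.

\begin{lemma}\label{lsep}
There are constants $N,\Lambda\ge1$ such that, for large $k$ and $D=\lceil\Lambda n/k\rceil$, the following holds w.h.p. Let $W$ be any set of at least $\e n$ variables. Let $P_1,\ldots,P_N$ be any $D$-separated pairs, all within distance $n/\sqrt k$ of $P_1$, with $|\Delta(P_1)|\le n/3$. Then for some $i$, at least $\delta|W|$ variables of $W$ are free for $P_i$.
\end{lemma}

For the rest of this section, assume that $F$ satisfies the conclusions of Lemmas~\ref{lrep} and~\ref{lsep}. Every family of pairs that we use lies within distance $20ND$ of a pair with $|\Delta|\le n/4$. For large $k$, such a family meets the last two conditions of Lemma~\ref{lsep}.

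\begin{definition}
A pair is \emph{safe} if every pair within distance $2D$ of it has at least $\delta n$ free variables. A solution $\s$ is \emph{safe} if $(\s,\s)$ is safe.
\end{definition}

\begin{observation}\label{osafe}
Among any $N$ such pairs that are $5D$-separated, one is safe.
\end{observation}

Otherwise, each of them is within distance $2D$ of a pair with fewer than $\delta n$ free variables. These new pairs are $D$-separated, which contradicts Lemma~\ref{lsep} with $W=V$.

A \emph{joint flip} in a pair $P$ of solutions flips, in both solutions, a variable outside $\Delta(P)$ that is free for $P$. It gives a pair of solutions with the same set $\Delta$.

\begin{lemma}\label{lesc}
Let $P$ be a pair of solutions with $|\Delta(P)|\le2\e n$, such that every pair within distance $D$ of $P$ has at least $\delta n$ free variables. Let $W\subseteq V\setminus\Delta(P)$ with $|W|\ge\e n$. Then there are $N$ sequences of $6D$ joint flips starting at $P$, such that no variable is used twice in all of them together, and the last $5D$ flips of each sequence are in $W$. The $N$ resulting pairs are $12D$-separated, so one of them is safe.
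\end{lemma}

\begin{proof}
We build $2N$ sequences in turn, never reusing a variable. Each begins with $D$ arbitrary joint flips. These are available, as $\delta n>2\e n+12ND$. It then makes up to $5D$ joint flips in $W$, stopping early only if no unused variable of $W$ is free for the current pair.

The $2N$ final pairs are $2D$-separated. If a sequence stops early, then its final pair has at most $12ND<\delta|W|$ free variables in $W$. By Lemma~\ref{lsep}, fewer than $N$ sequences stop early. Take any $N$ of the others.
\end{proof}

\begin{proposition}\label{psafe}
Any two safe solutions are joined by a $1$-path of length $O(n^2)$.
\end{proposition}

\begin{proof}
Let $\s,\tau$ be safe. While $d(\s,\tau)>\e n$, apply Lemma~\ref{lesc} to $(\s,\s)$, with $W$ the set on which $\s$ and $\tau$ differ. This moves $\s$ to a safe solution that is closer to $\tau$ by at least $4D$. After $O(1)$ rounds we have $d(\s,\tau)\le\e n$.

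Next we obtain a safe pair. Apply Lemma~\ref{lesc} with $W=V$ to $(\s,\s)$ and to $(\tau,\tau)$. This gives solutions $\s_1,\ldots,\s_N$ joined to $\s$, and $\tau_1,\ldots,\tau_N$ joined to $\tau$, where the members of each list are at least $12D$ apart. Each $\s_i$ is at distance less than $6D$ from at most one $\tau_j$, and vice versa. Renumber so that this happens only when $i=j$. The pairs $(\s_i,\tau_i)$ are then $6D$-separated, so one of them, $P$, is safe. Also $|\Delta(P)|\le\e n+12D\le2\e n$.

Now repeat the following while $\Delta(P)\neq\emptyset$. Lemma~\ref{lrep} moves $P$ to a pair $P'$ of solutions with $|\Delta(P')|=|\Delta(P)|-1$. Since $P$ is safe and $P'$ is within distance $n/k\le D$ of it, Lemma~\ref{lesc} applies to $P'$ with $W=V\setminus\Delta(P')$. It moves $P'$ to a safe pair without changing $\Delta$. This is our new $P$.

Each round uses $O(n)$ flips, and after at most $2\e n$ rounds the two solutions coincide.
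\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt3}]
Set $L=10N\Lambda+1$. Consider a $1$-component of diameter at least $Ln/k\ge10ND$. From any of its solutions, some $1$-path reaches distance $5ND$. This path contains solutions at distances exactly $5D,10D,\ldots,5ND$ from its start. By Observation~\ref{osafe} one of them is safe. So by Proposition~\ref{psafe} there is at most one such component.

Suppose that $\s$ lies in a component of smaller diameter. Starting from $\s$, flip free variables for as long as possible, never using one twice. We stop within $Ln/k$ steps, at a solution with at most $Ln/k$ free variables. The expected number of assignments with so few free variables is at most $2^n(1-e^{-A})^ne^{o_k(1)n}$. So w.h.p.\ a bound of the same form holds for the number of such $\s$. By Lemma~\ref{lcount} there are w.h.p.\ at least $2^ne^{-o_k(1)n}$ solutions in all. Hence the large component exists and misses only an $e^{-\Omega(n)}$ fraction of them.
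\end{proof}

\section{Unfrozen solutions below the threshold}\label{sbelow}

We now take $A=2$. It remains to show that every solution can travel far enough to reach a safe one. This is the only place where the constants $\ln2$ and $a^*$ enter the proof of connectivity.

\begin{lemma}\label{lload}
For every $\eta>0$ there is an $f>0$, independent of $k$, such that w.h.p.:
\begin{enumerate}
\item[(a)] if $a\le\ln2-\eta$, then every assignment has at least $4fn$ free variables;
\item[(b)] if $a\le a^*-\eta$, then every assignment has at least $4fn$ variables of load at most $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a fixed assignment, the count is binomial with parameters $n$ and $p$, where $p=e^{-a}$ in (a) and $p=(1+a)e^{-a}$ in (b). In both cases $p$ exceeds $\frac12$ by an amount bounded below in terms of $\eta$. So $2^n\sum_{j<4fn}\binom nj(1-p)^{n-4fn}$ is exponentially small when $f$ is small.
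\end{proof}

\begin{proof}[Proof of Theorem~\ref{mt2}]
By Lemma~\ref{lload}(a), from any solution we can flip $5ND<4fn$ distinct variables, one at a time. The solutions reached after $5D,10D,\ldots,5ND$ steps include a safe one, by Observation~\ref{osafe}. Now apply Proposition~\ref{psafe}.
\end{proof}

Above $\ln2$ we cannot count on free variables, and we use variables of load 1 instead. Draw an arc from each such variable to the other variables in its critical constraint. Flipping all the variables of a directed cycle keeps those constraints satisfied. The work, done in Appendix~\ref{acyc}, is to find a short cycle that breaks no other constraint.

\begin{lemma}\label{lcyc}
Let $a\le a^*-\eta$ and let $k$ be large. W.h.p., for every solution $\s$ and every set $U$ of at most $n/\sqrt k$ variables, there is a set $S\subseteq V\setminus U$ with $1\le|S|\le\ln n$ such that $\s\oplus S$ is a solution.
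\end{lemma}

\begin{proof}[Proof of Theorem~\ref{mt}(a)]
Start at any solution and apply Lemma~\ref{lcyc} repeatedly, with $U$ the set of variables flipped so far, until $|U|\ge6ND$. The resulting $(\ln n)$-path contains $N$ solutions that are pairwise at least $5D$ apart. One of them is safe. By Proposition~\ref{psafe}, all solutions lie in a single $(\ln n)$-component.

By Lemma~\ref{lcount} there is w.h.p.\ an NAE-solution $x$. This component contains both $x$ and $-x$, so no variable is frozen.
\end{proof}

\noindent\textbf{Remark.} The paths can be found in polynomial time. The sets in Lemma~\ref{lcyc} are found by searching polynomially many short directed paths, and the proofs of Lemmas~\ref{lrep} and~\ref{lesc} are efficient procedures. We never need to recognize a safe pair. Before the final loop of Proposition~\ref{psafe} we choose among $N$ candidates only $O(1)$ times, so we can try all choices. In the loop we keep a list of $N$ pairs, at least one of which is safe, and we run the two procedures on each of them. They succeed on the safe one. Whichever pair they succeed on, its $N$ outputs include a safe pair, and they form the next list.

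\section{Frozen solutions above the threshold}\label{sabove}

Set $\beta=k^{-5}$. The solutions that we need are exponentially rare, and we find them by a second moment argument in Appendix~\ref{atwo}.

\begin{lemma}\label{ltwo}
Let $a^*+\eta\le a\le\sqrt k$ and let $k$ be large. W.h.p.\ $F$ has an NAE-solution $x$ such that:
\begin{enumerate}
\item[(a)] all but at most $\beta n/4$ variables have load at least $2$;
\item[(b)] for every set $S$ with $\beta n\le|S|\le2\beta n$, fewer than $\frac32|S|$ critical constraints have both their essential variable and some other variable in $S$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{mt}(b)]
Take $x$ from Lemma~\ref{ltwo}. Call $S\subseteq V$ \emph{flippable} if every critical constraint whose essential variable is in $S$ has another variable in $S$. If $x\oplus S$ is a solution then $S$ is flippable. A union of flippable sets is flippable.

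No flippable set has size in $[\beta n,2\beta n]$. Indeed, by (a) such a set would account for at least $2(|S|-\beta n/4)\ge\frac32|S|$ constraints of the kind limited by (b). So the union of two flippable sets of size less than $\beta n$ again has size less than $\beta n$. Hence the union $S^*$ of all of them has size less than $\beta n$.

Along a $(\beta n)$-path from $x$, the set of changed variables is flippable, and its size grows by at most $\beta n$ per step. So its size stays below $\beta n$, and it stays inside $S^*$. Thus every variable outside $S^*$ is $(\beta n)$-frozen, and the solution $-x$ lies in a different component.
\end{proof}

\section{Further challenges}

The most immediate problem is to show that Theorem~\ref{mt2} is sharp. We expect that for $a>\ln2$ there are solutions with $1$-frozen variables, in which case single flips and steps of size $\ln n$ have different thresholds. The difficulty is that such solutions are fragile. Appendix~\ref{atwo} tolerates a small linear number of variables with too little load, whereas between $\ln2$ and $a^*$ a few free variables could start a cascade that frees the rest.

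A second problem is to bound the mixing time of Glauber dynamics from a worst-case start. It is natural to guess that it is polynomial throughout the range of Theorem~\ref{mt2}.

Finally, one could ask for the exact threshold for each fixed $k$, and whether a version of Theorem~\ref{mt3} persists up to the clustering threshold. Our argument needs a constant fraction of the variables to be free for two solutions at once, and this fails when $a$ grows with $k$.

\appendix
\begin{center}{\Large\bf Appendix}\end{center}

\section{Expansion: proof of Lemma~\ref{lexp}}\label{aexp}

(a) Fix $w\le\delta_0n$ and let $t$ be the least integer exceeding $(1+\zeta)w/(\theta k)$. Since $M\le A2^kn/k$ and $t\ge w/k$, we have $eM/t\le4^kn/w$. The probability that some set of size $w$ has $t$ offending constraints is at most
\[
\Big(\frac{en}{w}\Big)^w\Big(\frac{eM}{t}\Big)^t\Big(2^k(w/n)^{\theta k}\Big)^t
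\le\Big(\frac{en}{w}\Big)^w\Big(8^k(w/n)^{\theta k-1}\Big)^t .
\]
For small $\delta_0$ the last bracket is less than 1, so we may replace $t$ by $(1+\zeta)w/(\theta k)$. For large $k$ this gives at most $\big(e\,8^{2/\theta}(w/n)^{\zeta/2}\big)^w$. The sum over $1\le w\le\delta_0n$ is $o(1)$ when $\delta_0$ is small.

(b) Let $j=3\ln n/\ln k$ and $s=\lceil\theta k\rceil$. An offending subgraph contains a spanning tree and $s$ further edges. There are $O(16^j)$ shapes for the tree, rooted at a variable. In the expected number of copies, the root contributes a factor $n$, each constraint at most $2kM/n$, each other variable at most $k$, and each further edge at most $2kj^2/n$. Since $32k^2M/n\le e^k$, the expectation is at most
\[
O(n)\,(32k^2M/n)^j\,(2kj^2/n)^s\le n^{1+3k/\ln k-\theta k+o(1)}=o(1).
\]

(c) Each degree is binomial with bounded mean, so it exceeds $\ln n$ with probability $o(1/n)$. \qed

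\section{Separated pairs: proof of Lemma~\ref{lsep}}\label{asep}

There are at most $8^ne^{o_k(1)n}\le e^{3n}$ choices for $W$ and the pairs. Fix one. Say that $(i,u)$ is a \emph{target} of a constraint if $u$ is its essential variable for one of the two assignments of $P_i$. A constraint has at most $2N$ targets. Call it \emph{shared} if it has at least two.

Any two of our $2N$ assignments are at distance at most $n/2$. A shared constraint is critical either for two assignments from different pairs, which are at distance at least $\Lambda n/k$, or for the two assignments of one pair with different essential variables. By (\ref{both}), the expected number of shared constraints is at most
\[
(2N)^2An\big(e^{-\Lambda}+O(1/k)\big).
\]
In $k$-NAE-SAT a constraint can also be critical for $x$ and $y$ through opposite clauses. This is (\ref{both}) for $x$ and $-y$, where $s\ge\frac12$, and it is absorbed by the $O(1/k)$ term. So, given $N$, we can choose $\Lambda$ and then $k$ so that (\ref{tail}) applies: with probability at least $1-e^{-5n}$, there are at most $\delta\e n/4$ shared constraints.

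The numbers of unshared constraints with target $(i,u)$ are independent Poisson variables with means at most $2A$. Each is zero with probability at least $e^{-2A}=2\delta$. By the Chernoff bound, at least $\frac32\delta N|W|$ of the $N|W|$ variables with $u\in W$ are zero, except with probability $\exp(-\delta N\e n/16)$. We choose $N$ so that this is at most $e^{-5n}$.

The shared constraints have at most $2N\cdot\delta\e n/4\le\frac12\delta N|W|$ targets in all. So at least $\delta N|W|$ choices of $(i,u)$ with $u\in W$ are not the target of any constraint, which means that $u$ is free for $P_i$. Averaging over $i$ proves the lemma. \qed

\section{Repairs: proof of Lemma~\ref{lrep}}\label{arep}

Set $\theta=\delta/20$. Choose $\delta_0\le1$ so that Lemma~\ref{lexp}(a) holds with $\zeta=\theta/2$ for each of the proportions $\theta$, $\frac13$, $1-\theta$ and $1$.

Consider a pair $P=(x,y)$ and a set $Z\subseteq V$. A clause $c$ is \emph{threatened} by $Z$ if $T_x(c)\subseteq Z$ or $T_y(c)\subseteq Z$. For $u\notin Z$, the clause \emph{holds} $u$ if $u\in T_\omega(c)\subseteq Z\cup\{u\}$ for some $\omega\in\{x,y\}$. Let $h_Z(u)$ be the number of clauses that hold $u$, and let
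\[
B(Z)=\{u\notin Z:h_Z(u)\ge1\}.
\]
Adding $u$ to $Z$ creates at most $h_Z(u)$ newly threatened clauses. As long as $u$ stays outside $Z$, the number $h_Z(u)$ can only grow with $Z$. The complement of $B(\emptyset)$ is the set of variables that are free for $P$. For a given $Z$, the clauses of one constraint hold at most four variables, counted with multiplicity.

\subsection{Three bounds that hold for every pair}

\begin{claim}\label{cunif}
There are constants $\gamma_0\in(0,1]$ and $C$, and a positive function $\rho(\cdot)$, depending only on $A$, with the following property. Fix $\zeta>0$ and an integer $J$, and let $k$ be large. Then w.h.p., for every pair $P$:
\begin{enumerate}
\item[(a)] If $|Z|\le n/k$ and $|W|\le\rho(\zeta)n$, then $\sum_{u\in W\setminus Z}h_Z(u)\le\zeta n$.
\item[(b)] If $|Z|\le\gamma_0n/k$, then $|B(Z)\setminus B(\emptyset)|\le\delta n/4$.
\item[(c)] Suppose that $Z_1,\ldots,Z_J$ satisfy $|Z_i|\le n/k$ and $|B(Z_i)|\le(1-15\theta)n$. Then there are at most $Cn/k$ clauses that, for some $i$, are threatened by $Z_i$ and have at least $(1-3\theta)k$ variables in $B(Z_i)$.
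\end{enumerate}
\end{claim}

It is important that $C$ does not depend on $J$.

\begin{proof}
For fixed $P$ and $Z$, the expected number of clauses that hold a given variable is at most $(2+o(1))a(1+|Z|/n)^{k-1}\le6A$. So the number of constraints with a clause that holds a variable of $W$ is Poisson with mean at most $6A|W|$. Part (a) follows from (\ref{tail}) and a union bound over $x,y,Z,W$.

A variable of $B(Z)\setminus B(\emptyset)$ is held by a clause that has exactly one true literal outside $Z$ and at least one in $Z$. The expected number of such clauses is at most $(2+o(1))an\big((1+\gamma_0/k)^{k-1}-1\big)\le5A\gamma_0n$. Part (b) follows in the same way, for small $\gamma_0$.

For (c), there are $4^ne^{o_k(1)n}$ choices for $P,Z_1,\ldots,Z_J$. Fix one. Let $\mathcal T$ be the class of all possible constraints that have a clause threatened by some $Z_i$. The expected number of clauses of $F$ threatened by $Z_i$ is at most $(2+o(1))(an/k)(1+|Z_i|/n)^k\le6An/k$. By (\ref{tail}) we may therefore assume that $F$ has at most $\theta\delta_0n/(8J)$ constraints in $\mathcal T$.

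Let $B_i\subseteq B(Z_i)$ be the set of variables held, relative to $Z_i$, by clauses of constraints outside $\mathcal T$. Then $|B(Z_i)\setminus B_i|\le\theta\delta_0n/(2J)$. By Lemma~\ref{lexp}(a), at most $n/k$ constraints have $\theta k$ or more variables in one of the $J$ sets $B(Z_i)\setminus B_i$.

Every other constraint that contributes to (c) has, for some $i$ with $|B_i|\le(1-15\theta)n$, a clause that is threatened by $Z_i$ and has at least $(1-4\theta)k$ variables in $B_i$. Expose the constraints outside $\mathcal T$. This determines the sets $B_i$ and reveals nothing about the constraints in $\mathcal T$. Take a clause with independent literals, conditioned on $T_\omega(c)\subseteq Z_i$. Its variables are independent, and each lies in $B_i$ with probability $|B_i|/(n+|Z_i|)\le1-15\theta$. By Hoeffding's inequality, the number of constraints in question is Poisson with mean at most $6AJ(n/k)e^{-2\theta^2k}$. For large $k$, the probability that it reaches $5n/(\theta^2k)$ is at most
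\[
\big(e^{-\theta^2k}\big)^{5n/(\theta^2k)}=e^{-5n}.
\]
So (c) holds with $C=2+10/\theta^2$.
\end{proof}

Choose $\e\in(0,\delta/4)$ and $\gamma\in(0,\gamma_0]$ so that
\[
(2/\theta)(2\e+\gamma)\le\delta_0/2 .
\]
Set $\rho_1=\rho(\gamma/12)$ and $\rho_2=\rho(\rho_1/12)$, and choose $J>2C/\rho_1$. Assume that Lemma~\ref{lexp} holds, and that Claim~\ref{cunif} holds for this $J$ and for $\zeta\in\{\gamma/12,\rho_1/12\}$. The rest of the proof is deterministic.

Let $P=(\s,\tau)$ be as in Lemma~\ref{lrep}, and write $\Delta=\Delta(P)$. Since $P$ has $\delta n$ free variables, Claim~\ref{cunif}(b) gives
\begin{equation}\label{eB}
|B(Z)|\le(1-\tfrac34\delta)n=(1-15\theta)n\qquad\text{whenever }|Z|\le\gamma n/k .
\end{equation}

\subsection{The repair procedure}

We will grow a set $Z$, starting from one variable $v\in\Delta$. Whenever a clause is threatened, we add to $Z$ a new variable of that clause, called its \emph{helper}. To be sure that a new variable is available, we set aside a private reserve of variables for each clause that needs one.

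\medskip\noindent\textbf{Reserves.} We maintain a set $Y\supseteq\Delta$ of variables and a family of \emph{registered} constraints. To \emph{register} a constraint, we put it in the family and add its variables to $Y$. To \emph{close} $Y$, we repeatedly register any unregistered constraint that has at least $\theta k$ variables in $Y$.

Start with $Y=\Delta$. Suppose that $t'$ constraints have been registered while closing, and $t\le\gamma n/k$ others have been registered. Then $|Y|\le|\Delta|+kt+(1-\theta)kt'$. As long as $|Y|\le\delta_0n$, Lemma~\ref{lexp}(a) gives $kt'\le(1+\theta/2)|Y|$, and hence
\begin{equation}\label{eY}
|Y|\le(2/\theta)(|\Delta|+kt)\le\delta_0n/2 .
\end{equation}
Since $Y$ grows by at most $k$ variables at a time, (\ref{eY}) holds throughout.

First close $Y=\Delta$, and call the result $Y_0$. The constraints registered so far are \emph{initial}. By (\ref{eY}) and Lemma~\ref{lexp}(a), there are at most $4|\Delta|/(\theta k)<|\Delta|/2$ of them. So we can choose $v\in\Delta$ that is not essential in any initial constraint, for either $\s$ or $\tau$.

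Later on we will sometimes register one constraint and then close $Y$ again. Each constraint registered during such a step has more than $(1-\theta)k$ variables that were outside $Y$ before the step. By Lemma~\ref{lexp}(a), any $j$ of these constraints together contain at least $j(1-\theta)k/(1+\theta/2)\ge j(1-2\theta)k$ such variables. By Hall's theorem we can give each of them a \emph{reserve} of $\lfloor(1-2\theta)k\rfloor$ of its own variables, new to $Y$, so that the reserves are disjoint. Thus all reserves are disjoint from each other and from $Y_0$.

\medskip\noindent\textbf{An attempt.} Start with $Y=Y_0$, with only the initial constraints registered, and with $Z=\{v\}$. While some threatened clause $c$ has no helper, do the following.
\begin{enumerate}
\item If the constraint of $c$ is unregistered, register it, close $Y$ and assign reserves.
\item Choose a helper for $c$ from the reserve of its constraint, by the rule given below, and add it to $Z$.
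\end{enumerate}
The attempt \emph{fails} if $|Z|$ reaches $\lfloor\gamma n/k\rfloor$. Otherwise it \emph{succeeds}.

We have $Z\cap Y_0=\{v\}$. By the choice of $v$, no clause of an initial constraint is ever threatened, so the reserve in step 2 exists. When the reserve is first used, say for $c$, it is disjoint from $Z\cup\Delta$. So all its literals in $c$ are false under both $\s$ and $\tau$. In $k$-NAE-SAT they are then true in the opposite clause. Only one of them enters $Z$, so the opposite clause is never threatened. Hence each reserve is used at most once.

\medskip\noindent\textbf{A successful attempt proves the lemma.} Flip the helpers one at a time, in both $\s$ and $\tau$, in the reverse of the order in which they were chosen. Then flip $v$ in $\s$.

Consider a clause $c$ and $\omega\in\{\s,\tau\}$. If $T_\omega(c)\not\subseteq Z$, then $c$ keeps a true literal throughout. Otherwise $c$ has a helper, and we claim that it entered $Z$ after every variable of $T_\omega(c)$. This could fail only if $c$ was first threatened on account of the other solution $\omega'$. But then $T_\omega(c)$ and $T_{\omega'}(c)$ both lie in $Z$ and agree outside $\Delta$. So they differ at most in $v$, and they became subsets of $Z$ at the same moment. This proves the claim.

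The helper is therefore flipped before any variable of $T_\omega(c)$, and it satisfies $c$ from then on. So every intermediate assignment is a solution.

\subsection{Some attempt succeeds}

We make up to $J$ attempts, steering each one away from the earlier ones. Let $Z^-$ be the union of the final sets $Z$ of the earlier attempts. The helper for $c$ is chosen as follows.
\begin{itemize}
\item If some $u$ in the reserve has $h_Z(u)=0$, choose it.
\item Otherwise $c$ is \emph{hard}. If at least half of the reserve lies outside $Z^-$, choose a variable that minimizes $h_Z$ in that part of the reserve.
\item Otherwise $c$ is hard and \emph{exceptional}. Choose a variable that minimizes $h_Z$ in the whole reserve.
\end{itemize}

Suppose that all $J$ attempts fail. Consider one of them, and now let $Z$ denote its final set. At most $2\ln n$ clauses are threatened at the start, by Lemma~\ref{lexp}(c). Every other threatened clause is \emph{created} by the helper of a hard clause.

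The helper of a hard clause was preferred to at least $k/3$ other variables of its reserve, none of which is in $Z$. The number of clauses that it creates is therefore at most the average of $h_Z$ over those variables. The reserves are disjoint, so the helpers of any $j$ hard clauses together create at most
\begin{equation}\label{ecreate}
\frac3k\sum_{u\in W\setminus Z}h_Z(u)
\end{equation}
threatened clauses, for some set $W$ with $|W|\le jk$.

If there were at most $\rho_1n/k$ hard clauses, then (\ref{ecreate}) and Claim~\ref{cunif}(a) would give at most $\gamma n/(4k)+2\ln n$ threatened clauses in all. But $\lfloor\gamma n/k\rfloor-1$ clauses received helpers. So there are more than $\rho_1n/k$ hard clauses.

An exceptional clause has at least $k/3$ variables in $Z^-$, and $|Z^-|\le Jn/k$. By Lemma~\ref{lexp}(a) there are at most $4Jn/k^2\le\rho_2n/k$ exceptional clauses. By (\ref{ecreate}) and Claim~\ref{cunif}(a), their helpers create at most $\rho_1n/(4k)$ threatened clauses.

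It follows that at least $\rho_1n/(2k)$ hard clauses are created by helpers outside $Z^-$. If $c$ is created by the helper $u$, then $u\notin\Delta$, and so $u$ lies in both $T_\s(c)$ and $T_\tau(c)$. When $u\notin Z^-$, this shows that $c$ was not threatened in any earlier attempt.

So the $J$ attempts produce at least $J\rho_1n/(2k)>Cn/k$ distinct hard clauses. Each is threatened by the final set $Z$ of its attempt. Its whole reserve, apart from the helper, lies in $B(Z)$, and this is at least $(1-3\theta)k$ variables. In view of (\ref{eB}), this contradicts Claim~\ref{cunif}(c). \qed

\section{Short flippable sets: proof of Lemma~\ref{lcyc}}\label{acyc}

Take $f$ from Lemma~\ref{lload}(b), and take $\delta_0$ from Lemma~\ref{lexp} with $\theta=f/4$ and $\zeta=1$.

Given an assignment $x$, a critical constraint has a unique clause with one true literal. The variables of the first $\lfloor k/2\rfloor$ false literals of this clause are \emph{early}. Those of the other false literals, of which there are at least $k/3$, are \emph{late}. We build directed paths with early variables, and use the late ones to close a cycle.

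For fixed $x$ and $W$ with $|W|\ge2fn$, the expected number of critical constraints with fewer than $fk/2$ early variables in $W$ is $ne^{-\Omega(k)}$. By (\ref{tail}), w.h.p.
\begin{equation}\label{eearly}
\text{for all such $x$ and $W$, there are fewer than $fn$ of these constraints.}
\end{equation}
Assume that (\ref{eearly}) and the conclusions of Lemmas~\ref{lexp} and~\ref{lload}(b) hold.

Consider a solution $x$ and a set $U$ as in the lemma. If some variable outside $U$ is free, we are done. Otherwise the set $H$ of variables outside $U$ with load exactly 1 has size at least $3fn$. For $u\in H$, let $c(u)$ be the constraint in which $u$ is essential. The \emph{out-neighbours} of $u$ are the early variables of $c(u)$.

Repeatedly delete from $H$ any variable with fewer than $fk/2$ out-neighbours in the current set. If $fn$ variables were deleted, then the set remaining at that moment would violate (\ref{eearly}). So we end with a set $H'$ of at least $2fn$ variables, each having at least $fk/2$ out-neighbours in $H'$.

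Two variables \emph{conflict} if they lie in a common constraint that is not critical for $x$. A \emph{good path} is a directed path in $H'$ with at most $2\ln n/\ln k$ arcs, whose variables are distinct and do not conflict. Call $(v,u)$ \emph{good} if there is a good path from $v$ to $u$.

\begin{claim}\label{cgood}
At least $2f\delta_0n^2$ choices of $(v,u)$ are good.
\end{claim}

\begin{proof}
Fix $v\in H'$, and let $S_t$ be the set of endpoints of good paths from $v$ with $t$ arcs. Let $v=u_0,\ldots,u_t=u$ be such a path. In the incidence graph it gives the path $u_0,c(u_0),u_1,\ldots,u_t,c(u_t)$.

Consider an out-neighbour of $u$ that equals some $u_i$ or conflicts with some $u_i$. Add to this subgraph its edge to $c(u)$ and, in the second case, the edges that witness the conflict. Doing so for several such out-neighbours adds at least one independent cycle for each. By Lemma~\ref{lexp}(b), there are fewer than $fk/4$ of them. So, if $t+1\le2\ln n/\ln k$, then $c(u)$ has at least $fk/4$ variables in $S_{t+1}$.

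The constraints $c(u)$ are distinct. By Lemma~\ref{lexp}(a), either $|S_{t+1}|>\delta_0n$ or $|S_{t+1}|\ge(fk/8)|S_t|\ge k^{2/3}|S_t|$. The second alternative cannot hold for $\lfloor2\ln n/\ln k\rfloor$ steps in a row. So $(v,u)$ is good for more than $\delta_0n$ variables $u$.
\end{proof}

Now fix $x$ and $U$, and expose all of $F$ except the late variables of the constraints that are critical for $x$. This determines $H$, $H'$, the conflicts and the good choices $(v,u)$. The late variables of different constraints remain independent, and are uniform subject to being distinct from the other variables of their constraint.

Suppose that the conclusion of Claim~\ref{cgood} holds. Then there are at least $f\delta_0n$ variables $u$ such that $(v,u)$ is good for at least $f\delta_0n$ variables $v$. The probability that there is no good $(v,u)$ with $v$ a late variable of $c(u)$ is at most
\[
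(1-f\delta_0/2)^{(k/3)f\delta_0n}\le e^{-5n},
\]
for large $k$. Take a union bound over $x$ and $U$. W.h.p., for every $x$ and $U$ to which the claim applies, there is a good path $u_0,\ldots,u_t$ such that $u_0$ is a late variable of $c(u_t)$.

Let $S=\{u_0,\ldots,u_t\}$, so that $|S|\le\ln n$ and $S\cap U=\emptyset$. We check that $x\oplus S$ is a solution.
\begin{itemize}
\item A constraint that is not critical has at least two true literals in each clause. It has at most one variable in $S$, so it stays satisfied.
\item A clause with one true literal stays satisfied if that variable is outside $S$. Otherwise the clause belongs to some $c(u_i)$, and the next variable on the cycle supplies a new true literal.
\item In $k$-NAE-SAT, the opposite clause of a critical constraint has $k-1$ true literals. If all their variables were in $S$, then this constraint and the path would form a subgraph with at least $k-3$ independent cycles, contrary to Lemma~\ref{lexp}(b). \qed
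\end{itemize}

\section{Solutions with load two: proof of Lemma~\ref{ltwo}}\label{atwo}

We need $x$ both to satisfy every constraint and to have many critical constraints. Adding constraints hurts the first requirement and helps the second. We separate them by choosing $x$ from among the solutions of a denser instance.

Let the \emph{pool} $F^+$ be a random instance of the same model with parameter $\sqrt k$ in place of $a$, and let $M^+$ be its number of constraints. Give these constraints independent uniform labels in $[0,1]$, and let $F$ consist of the $M$ constraints with the smallest labels. Let $F'$ consist of those with labels at most $a'/\sqrt k$, where $a'=a^*+\eta/2$. W.h.p.\ $F'\subseteq F\subseteq F^+$. So it suffices to find an NAE-solution of $F^+$ that satisfies (a) in $F'$ and (b) in $F^+$.

Choose $\zeta>0$ with $(1-\zeta)a'>a^*$. Then there is a constant $p_0>\frac12$ such that, for large $k$, a variable with load at least $(1-\zeta)\sqrt k$ in $F^+$ has load at least 2 in $F'$ with probability at least $p_0$.

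Let $\mu=2^n(1-2^{1-k})^{M^+}\ge2^ne^{-3n/\sqrt k}$. For each $x$, the probability of being an NAE-solution of $F^+$ is $\mu/2^n$.

\subsection{Candidates}

A \emph{candidate} is an NAE-solution of $F^+$ that satisfies (b) in $F^+$, and for which all but at most $k^{-6}n$ variables have load at least $(1-\zeta)\sqrt k$ in $F^+$. Let $\mathcal S$ be the set of candidates.

Condition on a fixed $x$ being an NAE-solution. The constraints of $F^+$ remain independent, and each load is binomial with mean $(1+o_k(1))\sqrt k$. So the expected number of variables with load below $(1-\zeta)\sqrt k$ is $ne^{-\Omega(\sqrt k)}$. Changing one constraint changes this number by at most 2. By Azuma's inequality it exceeds $k^{-6}n$ with probability $e^{-\Omega(n)}$.

For a set $S$ of size $sn$, with $\beta\le s\le2\beta$, the number of constraints counted in (b) is binomial with mean at most $2k^{3/2}s^2n$. The probability that some set of this size violates (b) is at most
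\[
(e/s)^{sn}\big(4k^{3/2}s\big)^{3sn/2}=\big(8e\,k^{9/4}s^{1/2}\big)^{sn}\le2^{-\beta n}.
\]
By Markov's inequality, w.h.p.\ only $\mu e^{-\Omega(n)}$ NAE-solutions fail to be candidates. With Lemma~\ref{lcount}, this shows that w.h.p.
\begin{equation}\label{eS}
|\mathcal S|\ge\mu e^{-o(n)} .
\end{equation}

Choose $s_0\in(0,\frac12)$ so small that a Hamming ball of radius $s_0n$ has at most $(2p_0)^{n/2}$ points. Call $x,y$ \emph{distant} if $s_0n\le d(x,y)\le(1-s_0)n$. Let $N_{xy}$ be the number of constraints of $F^+$ that are critical for both $x$ and $y$.

Let $x,y$ be distant, and consider one random constraint. The probability that $x,-x,y,-y$ all satisfy it is at most $(1-2^{1-k})^2+2^{2-k}(1-s_0)^k$. By (\ref{both}), the probability that it is critical for both $x$ and $y$ is at most $(4+o(1))k^22^{-k}(1-s_0)^{k-2}$. Multiply over the $M^+\le2^kn$ constraints, sum over $x,y$ and apply Markov's inequality. We find that w.h.p.
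\begin{equation}\label{epair}
\sum_{x,y\in\mathcal S\text{ distant}}2^{N_{xy}}\le\mu^2e^{\kappa n},
\qquad\text{where }\kappa=7k^2(1-s_0)^{k-2}=e^{-\Omega(k)} .
\end{equation}

\subsection{Thinning the pool}

Fix a pool satisfying (\ref{eS}) and (\ref{epair}). From now on only $F'$ is random. It contains each constraint of the pool independently.

For $x\in\mathcal S$, let $E_x$ be the event that every variable whose load in $F^+$ is at least $(1-\zeta)\sqrt k$ has load at least 2 in $F'$. This is an intersection of independent events, one for each such variable, and each has probability at least $p_0$. So $\pr(E_x)\ge p_0^n$.

At most $N_{xy}$ of the events that make up $E_y$ involve a constraint that is critical for $x$. The intersection of the others is independent of $E_x$, and has probability at most $p_0^{-N_{xy}}\pr(E_y)$. Therefore
\[
\frac{\pr(E_x\cap E_y)}{\pr(E_x)\pr(E_y)}\le\min\big\{2^{N_{xy}},\,p_0^{-n}\big\}.
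\]
Let $X=\sum_{x\in\mathcal S}\mathbf 1_{E_x}/\pr(E_x)$, so that $\ex X=|\mathcal S|$. We use the first bound when $x,y$ are distant, and the second otherwise. This gives
\[
\frac{\ex X^2}{(\ex X)^2}\le\frac{\mu^2e^{\kappa n}}{|\mathcal S|^2}+\frac{2(2p_0)^{n/2}p_0^{-n}}{|\mathcal S|}\le e^{2\kappa n}.
\]
Here the second fraction is at most $2(2p_0)^{-n/2}e^{3n/\sqrt k+o(n)}=o(1)$. Hence $\pr(X>0)\ge e^{-2\kappa n}$.

Let $Q$ be the maximum, over $x\in\mathcal S$, of the number of variables with load at least 2 in $F'$. We have shown that $\pr(Q\ge b)\ge e^{-2\kappa n}$ for $b=(1-k^{-6})n$. Adding or removing one constraint changes $Q$ by at most 1. Whenever $Q\ge b$, this is certified by the presence of at most $2n$ constraints. So Talagrand's inequality, in the form given in \cite[Section 7.7]{as}, yields
\[
\pr\big(Q\le b-t\sqrt{2n}\big)\,\pr(Q\ge b)\le e^{-t^2/4}\qquad\text{for all }t>0 .
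\]
Take $t=\sqrt{12\kappa n}$. With probability at least $1-e^{-\kappa n}$,
\[
Q\ge\big(1-k^{-6}-\sqrt{24\kappa}\big)n\ge(1-\beta/4)n .
\]
A candidate attaining this maximum satisfies (a) in $F'$ and (b) in $F^+$, as required. \qed

\end{document}
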